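# A common prior does not help: the sample complexity of adaptive data analysis up to constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** A mechanism with $n$ samples must answer $k$ adaptively chosen statistical queries to within $\alpha$. Known attacks on computationally unbounded mechanisms give the analyst secret knowledge of the distribution. Elder (2016) and Nissim, Stemmer and Tsfadia (2023) left open whether far more queries can be answered when the two parties only share a prior. We show that they cannot: $O(n^2)$ queries defeat every mechanism.

More precisely, we prove that $\Omega(\sqrt{k\log(1/\alpha)}/\alpha)$ samples are necessary. This improves the best lower bound even for analysts who know the distribution. We also prove a matching upper bound for $k\ge\alpha^{-2}\log_2^9(1/\alpha)$. The attack uses the maximal-leakage inequality of Esposito, Gastpar and Issa with the usual roles reversed, to show that the *mechanism* cannot overfit.

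## 1. Introduction

### The problem

Let $P$ be a distribution on a finite set $\mathcal X$, and write $Pq=\mathbb E_{x\sim P}\,q(x)$. A mechanism receives $S=(x_1,\dots,x_n)\sim P^n$. An analyst asks $k$ queries $q:\mathcal X\to[-1,1]$, choosing each after seeing the earlier answers. The mechanism *succeeds* if every answer is within $\alpha$ of $Pq$. Both parties may be randomized and computationally unbounded.

- In the **standard model**, the analyst may know $P$. Let $n_{\rm std}(k,\alpha)$ be the least $n$ such that, for every $\mathcal X$, some mechanism succeeds with probability at least $2/3$ against every $P$ and every analyst.
- In the **Bayesian**, or **balanced**, **model** [Eld16, NST23], $P$ is drawn from a public prior and the analyst sees only the answers. Let $n_{\rm Bayes}(k,\alpha)$ be the least $n$ such that, for every $\mathcal X$, prior and analyst, some mechanism succeeds with probability at least $2/3$.

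Clearly $n_{\rm Bayes}\le n_{\rm std}$.

### Previous results

*Standard model.* Following Dwork et al. [DFH+15], Bassily et al. [BNS+16] proved $n_{\rm std}=\tilde O(\sqrt k/\alpha^2)$. Gribelyuk, Lin, Lyu, Majid, Woodruff, Yu and Zhou [GLL+26] recently improved this to
$$\big(\sqrt k/\alpha+1/\alpha^2\big)\cdot\operatorname{polylog}(k/\alpha).$$
The best lower bound is $\Omega(\sqrt k/\alpha+\log k/\alpha^2)$. Its first term is due to Hardt and Ullman [HU14] and Steinke and Ullman [SU15]; see also [LT24]. Its second term holds already for non-adaptive queries.

*Bayesian model.* The attacks of [HU14, SU15] need the analyst to know $P$, although such an analyst would have no reason to ask. Elder [Eld16] introduced the Bayesian model to remove this asymmetry. He showed that a family of mechanisms based on posterior means fails after $\tilde O(n^4)$ queries.

Nissim, Stemmer and Tsfadia [NST23] defeated all *polynomial-time* mechanisms with about $n^2$ queries, assuming public-key cryptography. They also showed that no attack with the structure of the known ones can defeat unbounded mechanisms. They left open "the possibility of constructing an inefficient mechanism that can answer many adaptive queries of a balanced adversary".

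To my knowledge, the only lower bound on $n_{\rm Bayes}$ was the non-adaptive one. For constant $\alpha$ this left an exponential gap, between $\log k$ and $\sqrt k$.

### New results

**Theorem 1.** There is an absolute constant $C$ with the following property. Let $n\ge1$, $0<\alpha\le1/2$ and $k\ge2\log_2(1/\alpha)$. There are a finite domain, a prior, and an analyst with no access to $P$, against which every mechanism succeeds with probability at most
$$C\left(\frac{n\alpha}{\sqrt{k\log(1/\alpha)}}+\frac1k\right).$$
The mechanism may know the prior, the analyst's algorithm, and every coin the analyst has tossed so far.

**Theorem 2.** Let $0<\alpha,\beta\le1/2$. In the standard model, some mechanism succeeds with probability at least $1-\beta$ using
$$O\left(\frac{\sqrt{k\log(1/\alpha\beta)}}{\alpha}+\frac{\log^5(k/\alpha\beta)}{\alpha^2}\right)$$
samples.

**Corollary 3.** For $0<\alpha\le1/2$ and $k\ge\alpha^{-2}\log_2^9(1/\alpha)$, both $n_{\rm Bayes}(k,\alpha)$ and $n_{\rm std}(k,\alpha)$ are
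$$\Theta\left(\frac{\sqrt{k\log(1/\alpha)}}{\alpha}\right).$$

Indeed, in this range the first term of Theorem 2, with $\beta=1/3$, dominates up to a constant. Theorem 1 gives the lower bound when $k\ge3C$, and for bounded $k$ the claim is trivial. Below this range, both quantities equal $\alpha^{-2}$ up to powers of $\log(1/\alpha)$.

Theorem 1 is the main result. Theorem 2 refines the mechanism of [GLL+26] and shows that the new factor $\sqrt{\log(1/\alpha)}$ is the right one.

### The idea of the attack

A fingerprinting attack gives each point a score and excludes points with extreme scores from later queries. A balanced analyst faces three obstacles.

1. **It cannot encrypt queries to make excluded points useless.** Our prior therefore contains coordinates for every possible history of the interaction. These are blank on the points excluded under that history.
2. **It cannot center the scores, since it does not know the true means.** It asks the mechanism for the population's average score and corrects by feedback.
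3. **The mechanism sees all future coordinates of its sample.** It could choose its answers to steer toward favorable ones. We include many independent copies of each coordinate and query a random copy. The history has small maximal leakage about the sample, so the inequality of [EGI21] shows that the copies at the chosen history are still typical on average.

The analyst never learns the true answer to the query on which the mechanism fails. This is why the barrier of [NST23] does not apply.

The extra logarithm comes from running $J\approx\log(1/\alpha)$ phases on nested sets, each with about half the mass of the previous one. Each phase lowers the number of sample points per unit of mass by about $\sqrt{k/J}/\alpha$, and these losses add up. This was suggested by the maximal variation of bounded martingales [MZ77].

## 2. Two tools

For random variables $U,V$ with finitely many values, the *maximal leakage* is
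$$\mathcal L(U\to V)=\log\sum_v\max_u\Pr(V=v\mid U=u),$$
where $u$ ranges over the support of $U$.

**Lemma 4** ([EGI21, Corollary 3]). For any family of sets $(E_v)$,
$$\Pr(U\in E_V)\le e^{\mathcal L(U\to V)}\max_v\Pr(U\in E_v).$$

*Proof.* The left side is $\sum_v\sum_{u\in E_v}\Pr(u)\Pr(v\mid u)$. Bound $\Pr(v\mid u)$ by its maximum over $u$. ∎

The second tool is a version of the fingerprinting lemma [Tar03, SU15, DSS+15]. We state it for a fixed function of the data, so that it can be combined with Lemma 4.

For $0<\gamma\le1/2$, let $\varphi(\theta)=\min\{1,\,2-2|\theta|/\gamma\}$ on $[-\gamma,\gamma]$. Let $\pi_\gamma$ be the distribution with density
$$\frac{\varphi(\theta)}{\kappa(1-\theta^2)}.$$
Since $\int\varphi=3\gamma/2$, the normalizing constant satisfies $\kappa\le2\gamma$.

Let $N\ge0$. Draw $\theta\sim\pi_\gamma$, and then draw $Y\in\{\pm1\}^N$ with independent entries of mean $\theta$. Define
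$$\Gamma_\gamma(Y)=\min_{s=\pm1}\ \mathbb E\Big[\gamma s\sum_{i=1}^N(Y_i-\theta)+16\cdot\mathbf 1\{s\theta\le-\gamma/2\}\ \Big|\ Y\Big].$$
Note that $-N\le\Gamma_\gamma\le N+16$.

**Lemma 5.** $\mathbb E\,\Gamma_\gamma(Y)\ge1/2$.

*Proof.* Let $f(Y)$ be a minimizing sign, and put $g(\theta)=\mathbb E[f\mid\theta]$. Differentiating $\prod_i(1+\theta Y_i)/2$ gives
$$(1-\theta^2)g'(\theta)=\mathbb E\Big[f\sum_i(Y_i-\theta)\,\Big|\,\theta\Big].$$
Let $I=\{\gamma/2\le|\theta|\le\gamma\}$, a set of length $\gamma$, and let $e(\theta)=\Pr(f\ne\operatorname{sgn}\theta\mid\theta)$. Integration by parts gives
$$\gamma\,\mathbb E\Big[f\sum_i(Y_i-\theta)\Big]=\frac\gamma\kappa\int\varphi g'=\frac2\kappa\int_I\operatorname{sgn}(\theta)\,g=\frac2\kappa\int_I(1-2e).$$

Put $\rho=\Pr(f\theta\le-\gamma/2)$, so that $\rho\ge\kappa^{-1}\int_I\varphi e$. The part of $I$ where $\varphi<1/4$ has length $\gamma/4$. Hence $\int_Ie\le\gamma/4+4\kappa\rho$. The last display is therefore at least $\gamma/\kappa-16\rho\ge1/2-16\rho$. ∎

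## 3. The attack

Set $\operatorname{sgn}0=1$. Call an answer $a$ to a query $q$ a *sign error* if $|Pq|>\alpha$ and $\operatorname{sgn}a\ne\operatorname{sgn}Pq$. A successful mechanism makes no sign error.

**Proposition 6.** Let $n,J,\ell\ge1$ be integers, and put $\alpha=2^{-J-7}$ and $k=2J\ell^2$. There are a prior and an analyst, who asks $k$ queries and uses only the signs of the answers, with the following property. For every mechanism, the probability $p$ of making no sign error satisfies
$$p\le\frac{1024\,n\alpha}{J\ell}+\frac{136}{J\ell^2}.$$

*Proof of Theorem 1 from Proposition 6.* Suppose $\alpha\le2^{-8}$. Round $\alpha$ up to a power of two, $2^{-J-7}$, so that $J=\Theta(\log(1/\alpha))$. Take $\ell=\lfloor\sqrt{k/2J}\rfloor\ge1$. Then $J\ell^2\ge k/8$ and $J\ell\ge\sqrt{Jk/8}$, which gives the theorem.

Now suppose $2^{-8}<\alpha\le1/2$. Apply the proposition with $J=1$ and $cn$ samples, where $c=2^{18}$. Regard each $c$-tuple of samples as one data point, and replace each query $q$ by $\operatorname{sgn}\sum_{i\le c}q(x^{(i)})$. If $|Pq|>2^{-8}$, Hoeffding's inequality shows that the new query's mean has the sign of $Pq$ and magnitude at least $1-2e^{-2}>1/2$. A successful mechanism for the new game therefore makes no sign error in the original game. ∎

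The rest of this section gives the construction, and Section 4 analyzes it.

### Parameters

Put
$$T=\ell^2,\qquad \eta=\frac1{32\ell},\qquad Q=\frac1{\eta\alpha},\qquad R=\big\lceil2592\,n^2(k+\ln(2nk))\big\rceil,$$
and let $\gamma_j=2^{j+3}\alpha$ for $0\le j<J$. Then $Q$ is an integer, $\gamma_j\le1/32$, and $\sum_j\gamma_j\le1/16$.

The attack has phases $j=0,\dots,J-1$, each consisting of $T$ rounds. Each round produces an index in $[R]$ and two signs. Each phase ends with a shift in $\mathbb Z_Q$.

A *history* is a possible list of all indices, signs and shifts produced before some round. Let $\mathcal H$ be the finite set of histories. The domain is
$$\mathcal X=\mathbb Z_Q^J\times\{-1,0,1\}^{\mathcal H\times[R]},$$
with coordinate functions $u_0,\dots,u_{J-1}$ and $y_{h,r}$.

### The analyst

Let $A_0=\mathcal X$. Phase $j$ begins with a set $A_j$ and the *score* $v=\frac12\mathbf 1_{A_j}$, a function on $\mathcal X$. In a round with history $h$, the *active set* is
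$$B_h=\{x\in A_j:|v(x)-\tfrac12|\le\tfrac14\}.$$
The analyst does the following.

1. Ask the query $v-\frac12\mathbf 1_{A_j}$. Let $\chi$ be the sign of the answer.
2. Draw $r\in[R]$ uniformly and ask the query $y_{h,r}$. Let $\psi$ be the sign of the answer.
3. Update $v\leftarrow v-\eta\,\mathbf 1_{B_h}\cdot(\psi\,y_{h,r}+\gamma_j\chi)$.

After $T$ rounds it draws $\sigma_j\in\mathbb Z_Q$ uniformly and sets
$$A_{j+1}=\{x:\ (u_j(x)+\sigma_j)\bmod Q<Qv(x)\}.$$

Scores stay in $[0,1]$ and are multiples of $1/Q$. An inactive point's score does not change, so the active sets decrease within a phase. The set $B_h$ is determined by $h$. Membership in it depends only on coordinates used earlier along $h$.

### The prior

For each history $h$ in phase $j$ and each $r\in[R]$, draw $\theta_{h,r}\sim\pi_{\gamma_j}$ independently. Given this array $\Theta$, a point $x\sim P$ is generated as follows.

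First draw the $u_j$ independently and uniformly. Then go through the histories in order of increasing length. If $x\notin B_h$, set $y_{h,r}=0$ for all $r$. If $x\in B_h$, draw the $y_{h,r}\in\{\pm1\}$ independently with means $\theta_{h,r}$.

The analyst uses no information about $\Theta$.

## 4. Proof of Proposition 6

Fix a phase $j$, and write $\gamma=\gamma_j$ and $A=A_j$. For its round $t\in[T]$, use the following notation:

- $H_t$ is the history and $B_t$ is the active set, with mass $\mu_t=P(B_t)$.
- $y_t$ is the selected coordinate and $\theta_t$ is its parameter.
- $\chi_t$ and $\psi_t$ are the two signs.
- $v_t$ is the score after the round, and $v_0=\frac12\mathbf 1_A$.
- $O_t$ is the event that no sign error occurred before this round, in this or any earlier phase. The event $O_{T+1}$ covers the whole phase.

Define
$$\Delta_t=-\eta(\psi_t\theta_t+\gamma\chi_t),\qquad D_t=\sum_{s\le t}\Delta_s,\qquad M_t=\eta\sum_{s\le t}\psi_s\mathbf 1_{B_s}\,(y_s-\theta_s).$$
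Here $\Delta_t$ and $D_t$ are numbers, while $M_t$ is a function on $\mathcal X$. Let $d_t(x)$ count the rounds $s\le t$ in which $x$ is active. These rounds form an initial segment, so
$$v_t(x)=\tfrac12+D_{d_t(x)}-M_t(x)\qquad(x\in A).\tag{1}$$

### 4.1 Feedback keeps the population centered

**Lemma 7.** For $t\le T$, on the event $O_t$ we have $\mu_t>2^{-j-2}$, and $|D_s|\le3\gamma$ for all $s\le t$.

*Proof.* Fix $\Theta$ and the entire interaction. All expectations in this proof are over a fresh point $x\sim P$, so the signs are constants.

We use induction over phases, with the additional hypothesis
$$|P(A_j)-2^{-j}|\le4\alpha\quad\text{if no sign error precedes phase }j.\tag{2}$$
This holds for $j=0$. Write $m=P(A)$. Since $4\alpha\le2^{-j-6}$, hypothesis (2) gives $\frac34\,2^{-j}\le m\le2^{1-j}$.

*The mean score.* Let $F_t=P(v_t-\frac12\mathbf 1_A)$. Then $F_0=0$ and
$$F_t-F_{t-1}=\mu_t\Delta_t,\qquad|\mu_t\Delta_t|\le2^{1-j}\cdot2\eta\gamma\le\alpha.$$
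Also $\chi_t\Delta_t\le0$, because $|\theta_t|\le\gamma$.

The first query of round $t$ has mean $F_{t-1}$. If $|F_{t-1}|>\alpha$ and there is no sign error, then $\chi_t=\operatorname{sgn}F_{t-1}$, and so $|F_t|\le|F_{t-1}|$. If $|F_{t-1}|\le\alpha$, then $|F_t|\le2\alpha$. Thus $|F_t|\le2\alpha$ as long as no sign error has occurred.

*The drift and the active mass.* We show by induction on $t$ that, on $O_t$, we have $\mu_t>2^{-j-2}$ and $|D_s|\le2\gamma$ for $s<t$. For $t=1$ this holds because $\mu_1=m$.

Suppose it holds for $t$ and that $O_{t+1}$ occurs. Since $1/\mu_s$ is nondecreasing, summation by parts gives
$$|D_t|=\Big|\frac{F_t}{\mu_t}-\sum_{s<t}F_s\Big(\frac1{\mu_{s+1}}-\frac1{\mu_s}\Big)\Big|\le\frac{4\alpha}{\mu_t}\le2\gamma\le\frac1{16}.$$
Under $P$, the summands of $M_t$ are martingale differences. Hence $P(M_t^2)\le\eta^2Tm=m/1024$. By (1), a point of $A$ that is inactive after round $t$ has $|M_t|>1/8$. By Chebyshev's inequality such points have mass at most $m/16$. So $\mu_{t+1}\ge15m/16>2^{-j-2}$, completing the induction on $t$.

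On $O_t$ we then also have $|D_t|\le|D_{t-1}|+2\eta\gamma\le3\gamma$, whatever happens in round $t$.

*The next phase.* Under $P$, the coordinate $u_j$ is uniform and independent of $v_T$. Therefore $P(A_{j+1})=Pv_T=m/2+F_T$. On $O_{T+1}$ this is within $4\alpha$ of $2^{-j-1}$, which is (2) for phase $j+1$. ∎

### 4.2 The mechanism cannot steer

Define the correlation between the answer and the sample by
$$Z_t=\psi_t\sum_{i:\,x_i\in B_t}\big(y_t(x_i)-\theta_t\big).$$

**Lemma 8.** In every round,
$$\gamma\,\mathbb E[\mathbf 1_{O_t}Z_t]\ \ge\ \frac p4-\frac1k-16\Pr(O_t\setminus O_{t+1}).$$

*Proof.* For a history $h$ of this round, let $Y_{h,r}=(y_{h,r}(x_i))_{i:\,x_i\in B_h}$ and
$$\bar\Gamma_h(S)=\frac1R\sum_{r=1}^R\Gamma_\gamma(Y_{h,r}).$$

*Step 1: reduction to a fixed test.* As a function of $\Theta$, the likelihood of $S$ is proportional to
$$\prod_{h,r}\ \prod_{i:\,x_i\in B_h}\big(1+\theta_{h,r}\,y_{h,r}(x_i)\big).$$
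So the parameters are independent given $S$. The posterior of $\theta_{h,r}$ is its posterior given $Y_{h,r}$ in the experiment of Section 2.

Condition on $S$ and on all coins of both parties. This determines the interaction, because neither party sees $\Theta$, and it leaves the posterior unchanged. The event $O_t$ now depends only on the parameters of coordinates selected in earlier rounds. It is therefore conditionally independent of $\theta_t$.

Let $r_t$ be the index drawn in this round. By the definition of $\Gamma_\gamma$,
$$\mathbb E\Big[\mathbf 1_{O_t}\big(\gamma Z_t+16\cdot\mathbf 1\{\psi_t\theta_t\le-\gamma/2\}\big)\Big]\ge\mathbb E\big[\mathbf 1_{O_t}\Gamma_\gamma(Y_{H_t,r_t})\big]=\mathbb E\big[\mathbf 1_{O_t}\bar\Gamma_{H_t}(S)\big].\tag{3}$$
The equality holds because $r_t$ is uniform and independent of $(\Theta,S,H_t)$, which determines $O_t$.

*Step 2: a fixed history.* Fix $h$ and condition on which sample points lie in $B_h$. With $\Theta$ integrated out, $Y_{h,1},\dots,Y_{h,R}$ are independent and distributed as in Lemma 5. The values of $\Gamma_\gamma$ lie in an interval of length at most $18n$. Lemma 5 and Hoeffding's inequality give
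$$\Pr\big(\bar\Gamma_h(S)<1/4\big)\le e^{-R/(2592n^2)}.$$

*Step 3: the history chosen by the mechanism.* For every value of $S$, the probability that $H_t=h$ is at most the probability that the analyst's coins equal those recorded in $h$. There are at most $2^k$ sign sequences, so summing over $h$ gives $\mathcal L(S\to H_t)\le k\log2$. By Lemma 4,
$$\Pr\big(\bar\Gamma_{H_t}(S)<1/4\big)\le2^ke^{-R/(2592n^2)}\le\frac1{2nk}.$$
Since $\bar\Gamma_h\ge-n$ and $\Pr(O_t)\ge p$, the right side of (3) is at least $p/4-1/k$.

*Step 4: the penalty term.* Suppose $O_t$ holds and $\psi_t\theta_t\le-\gamma/2$. By Lemma 7,
$$|Py_t|=\mu_t|\theta_t|>2^{-j-2}\gamma/2=\alpha,$$
and $\psi_t$ is the wrong sign. So this event is contained in $O_t\setminus O_{t+1}$. Substituting in (3) proves the lemma. ∎

### 4.3 The sample runs out

Let $N_j=\#\{i:x_i\in A_j\}$ if no sign error occurs in the phases before $j$, and let $N_j=0$ otherwise. We claim that, in phase $j$,
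$$\mathbf 1_{O_{T+1}}\sum_iv_T(x_i)\le\big(\tfrac12+3\gamma\big)N_j-\eta\sum_{t=1}^T\mathbf 1_{O_t}Z_t.\tag{4}$$

If $O_1$ fails, both sides are zero. Otherwise let $s\le T$ be the last round for which $O_s$ holds. Sum (1) at time $s$ over the sample points in $A$ and apply Lemma 7. This shows that the right side of (4) is at least $\sum_iv_s(x_i)$. That sum is nonnegative, and $s=T$ on $O_{T+1}$. This proves (4).

The shift $\sigma_j$ is independent of everything before it, and it puts $x_i$ in $A_{j+1}$ with probability $v_T(x_i)$. So the left side of (4) has expectation $\mathbb EN_{j+1}$.

Put $a_j=2^j\,\mathbb EN_j$. Since $2^{j+1}/\gamma_j=1/(4\alpha)$, Lemma 8 gives
$$a_{j+1}\le(1+6\gamma_j)\,a_j-\frac\eta{4\alpha}\Big(\frac{pT}4-b_j\Big),$$
where
$$b_j=T/k+16\Pr(\text{the first sign error is in phase }j).$$
We have $a_0=n$, $\sum_jb_j\le17$ and $\prod_j(1+6\gamma_j)\le e^{3/8}<2$. Iterating,
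$$0\le a_J\le2n-\frac\eta{4\alpha}\Big(\frac{pJT}4-34\Big).$$
Substituting $\eta=1/(32\ell)$ and $T=\ell^2$ proves Proposition 6, and hence Theorem 1. ∎

## 5. The matching upper bound

The reference weights and the hierarchy with coupled updates below are ideas of [GLL+26]. To obtain the sharp leading term, we release answers with bounded noise and make the first block's privacy parameters independent of $k$. Notation in this section is independent of Sections 3 and 4.

An interactive algorithm is $(\varepsilon,\delta)$-*private* if, for every adversary and every two datasets differing in one entry, the two laws of the transcript satisfy $\nu(E)\le e^\varepsilon\nu'(E)+\delta$ for all events $E$. A query has *sensitivity* $\Delta$ if changing one entry changes its value by at most $\Delta$. We use two published results, for $\varepsilon\le1$ and $\delta\le1/2$.

**Bounded noise** [DK22, Theorem 1.1]. Suppose $\delta\ge\exp(-k/(\log^2k\,\log^4\log k))$. Then an $(\varepsilon,\delta)$-private algorithm answers $k$ adaptive queries of sensitivity $\Delta$, with error always $O(\Delta\sqrt{k\log(1/\delta)}/\varepsilon)$.

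**Sparse vector** [DR14, Section 3.6]. An $(\varepsilon,\delta)$-private algorithm compares up to $N$ adaptive queries of sensitivity $\Delta$ with a threshold, and halts after reporting "above" $c$ times. With probability $1-\beta'$, all its reports are correct up to a margin of
$$O\big(\Delta\varepsilon^{-1}\sqrt{c\log(1/\delta)}\,\log(Nc/\beta')\big).$$

**Lemma 9** (reference weights, after [GLL+26]). Let $W$ be an $(\varepsilon,\delta)$-private output computed from $S\sim P^n$, where $\varepsilon\le1/2$. Suppose $W$ determines at most $k$ queries, and let $\lambda>0$. Except with probability $2\delta/\lambda+2ke^{-n\lambda^2/8}$, there are weights $w_i^*\in[1-2\varepsilon,1+2\varepsilon]$ such that each of these queries satisfies
$$\Big|\frac1n\sum_iw_i^*q(x_i)-Pq\Big|\le2\lambda.$$

*Proof.* Let $p_i$ be the conditional law of $x_i$ given $(W,x_{<i})$. Let $f_i$ be the ratio $P/p_i$ clipped to $[e^{-\varepsilon},e^\varepsilon]$, with $f_i=e^\varepsilon$ where $p_i=0$. Set $w_i^*=f_i(x_i)$.

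Let $x'\sim P$ be independent. Exchanging $x_i$ and $x'$ shows that the laws of $(W,x_{<i},x_i)$ and $(W,x_{<i},x')$ satisfy the privacy inequality in both directions. Hence
$$\xi_i:=\sum_x|f_i(x)p_i(x)-P(x)|=\sum_x\big(P(x)-e^\varepsilon p_i(x)\big)_++\sum_x\big(e^{-\varepsilon}p_i(x)-P(x)\big)_+$$
has mean at most $2\delta$. By Markov's inequality, $\frac1n\sum_i\xi_i\le\lambda$ except with probability $2\delta/\lambda$.

Given $(W,x_{<i})$, the variable $w_i^*q(x_i)$ lies in $[-2,2]$ and has mean within $\xi_i$ of $Pq$. Apply the Azuma–Hoeffding inequality conditionally on $W$, and take a union bound over the queries. ∎

### Proof of Theorem 2

*Parameters.* Let $L=\log(k/\alpha\beta)$, and let $J$ be the least positive integer with $2^J\ge64J/\alpha$. Put
$$\tau=\frac\alpha{16J},\qquad\varepsilon_j=2^{-j},\qquad\delta=\frac{\beta\tau}{100J},\qquad c_j=\Big\lfloor\frac{2J}{4^j\tau^2}\Big\rfloor+1.$$
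Then $4/\tau\le2^J\le8/\tau$, so $c_j=O(J4^{-j}\tau^{-2})$ for $j\le J$. Also $J=O(L)$ and $\log(1/\delta)=O(\log(1/\alpha\beta))$.

Split the sample into blocks $S_1,\dots,S_J$. For a large constant $C'$, each block has $\lceil C'L^4/\alpha^2\rceil$ points. The block $S_1$ has a further $\lceil C'\sqrt{k\log(1/\alpha\beta)}/\alpha\rceil$ points. The total is as claimed.

*The mechanism.* Maintain functions $w_j:\mathcal X\to[1-2\varepsilon_j,1+2\varepsilon_j]$, initially equal to $1$. For the current query $q$, let $e_j$ be the average of $w_jq$ over $S_j$. For each $j<J$, run a sparse vector instance $V_j$ with threshold $4\tau$, cap $c_j$ and privacy $(\varepsilon_j/4,\delta)$.

On receiving $q$, scan all pairs $(j,s)$ with $j<J$ and $s=\pm1$, submitting $s(e_{j+1}-e_j)$ to $V_j$. On a report of "above", update
$$w_j\leftarrow w_j+\tau sq,\qquad w_{j+1}\leftarrow w_{j+1}-\tau sq/4,$$
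clip both functions to their ranges, and restart the scan. Abort if a cap is reached.

When a full scan reports no "above", release $e_1$ through the bounded-noise algorithm with privacy $(1/4,\delta)$. Give that algorithm a budget of $k+O(\log^2(1/\delta))$ queries, so that its condition on $\delta$ holds.

*Privacy.* Let $W$ consist of all queries, answers and reports. The functions $w_j$ are determined by the preceding part of $W$, so $e_j$ has sensitivity at most $4/|S_j|$.

Each block $S_j$ is used by at most two subroutines, and each of these is $(\varepsilon_j/2,\delta)$-private. Change an entry in one subroutine at a time, treating everything else as part of the adversary, as in [VW21]. This shows that $W$ is $(\varepsilon_j,3\delta)$-private in $S_j$.

*The good event.* Each $V_j$ receives at most $2(k+\sum_ic_i)$ queries. With $\beta'=\beta/(4J)$, its margin is
$$O\Big(\frac{\alpha^2}{C'L^4}\cdot\frac{\sqrt J\,L^{3/2}}\tau\Big),$$
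which is at most $\tau$ for large $C'$. The released noise is at most $\alpha/2$ by the choice of $|S_1|$.

Apply Lemma 9 to each block with $\lambda=\tau/4$. With probability at least $1-\beta$, both of the following hold:

- All reports are correct up to margin $\tau$.
- Every block has reference weights $w_j^*$ whose estimates $e_j^*$ are within $\tau/2$ of $Pq$ for every query asked.

Assume this event from now on.

*No abort.* Let $\|\cdot\|_j$ be the root mean square over the positions of $S_j$, and put
$$\Phi=\sum_j4^j\|w_j-w_j^*\|_j^2.$$
Initially $\Phi\le4J$, and clipping cannot increase $\Phi$.

When $V_j$ reports "above", we have $s(e_{j+1}-e_j)\ge3\tau$ and $|e_{j+1}^*-e_j^*|\le\tau$. Expanding the squares, the update changes $\Phi$ by at most
$$4^j\Big[-2\tau s(e_{j+1}-e_j)+2\tau s(e_{j+1}^*-e_j^*)+\tfrac54\tau^2\Big]\le-2\cdot4^j\tau^2.$$
So $V_j$ reports "above" at most $2J/(4^j\tau^2)<c_j$ times, and the mechanism never aborts.

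*Accuracy.* When an answer is released, $|e_{j+1}-e_j|\le5\tau$ for every $j<J$. Also $|e_J-Pq|\le4\varepsilon_J+\tau/2\le2\tau$. Hence $|e_1-Pq|\le5J\tau<\alpha/2$, and the released answer is within $\alpha$ of $Pq$. ∎

## 6. What remains open

The domain in Theorem 1 is finite but very large: $\log\log|\mathcal X|=O(k\log(nk/\alpha))$. The theorem settles the domain-independent question. It does not decide whether a common prior helps on $\{0,1\}^d$ with $d$ polynomial in $n$.

For $k<\alpha^{-2}\log_2^9(1/\alpha)$, the exact logarithmic factor multiplying $\alpha^{-2}$ is not determined here in either model.

## References

- [BNS+16] R. Bassily, K. Nissim, A. Smith, T. Steinke, U. Stemmer, J. Ullman. Algorithmic stability for adaptive data analysis. STOC 2016. arXiv:1511.02513.
- [DFH+15] C. Dwork, V. Feldman, M. Hardt, T. Pitassi, O. Reingold, A. Roth. Preserving statistical validity in adaptive data analysis. STOC 2015.
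- [DK22] Y. Dagan, G. Kur. A bounded-noise mechanism for differential privacy. COLT 2022. arXiv:2012.03817.
- [DR14] C. Dwork, A. Roth. *The Algorithmic Foundations of Differential Privacy*. 2014.
- [DSS+15] C. Dwork, A. Smith, T. Steinke, J. Ullman, S. Vadhan. Robust traceability from trace amounts. FOCS 2015.
- [EGI21] A. R. Esposito, M. Gastpar, I. Issa. Generalization error bounds via Rényi-, $f$-divergences and maximal leakage. IEEE Trans. Inf. Theory, 2021; arXiv, December 2019.
- [Eld16] S. Elder. Challenges in Bayesian adaptive data analysis. arXiv:1604.02492.
- [GLL+26] E. Gribelyuk, H. Lin, X. Lyu, M. Majid, D. P. Woodruff, H. Yu, S. Zhou. Adaptive data analysis and adversarial robustness on insertion-deletion streams. arXiv:2611.08699.
- [HU14] M. Hardt, J. Ullman. Preventing false discovery in interactive data analysis is hard. FOCS 2014.
- [LT24] X. Lyu, K. Talwar. Fingerprinting codes meet geometry. arXiv:2412.14396.
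- [MZ77] J.-F. Mertens, S. Zamir. The maximal variation of a bounded martingale. Israel J. Math., 1977.
- [NST23] K. Nissim, U. Stemmer, E. Tsfadia. Adaptive data analysis in a balanced adversarial model. NeurIPS 2023. arXiv:2305.15452.
- [SU15] T. Steinke, J. Ullman. Interactive fingerprinting codes and the hardness of preventing false discovery. COLT 2015.
- [Tar03] G. Tardos. Optimal probabilistic fingerprint codes. STOC 2003.
- [VW21] S. Vadhan, T. Wang. Concurrent composition of differential privacy. TCC 2021.
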